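\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}{\noindent {\bf Proof.  }}{\hfill$\Box$\medskip}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Approximately counting multilinear terms of degree $k$\\ in $O^*(2^k)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given any monotone arithmetic circuit, the sum of the coefficients of its degree-$k$ multilinear terms can be approximated within a factor $1\pm\varepsilon$ in randomized $O^*(2^k\varepsilon^{-2})$ time. This matches the best known bound for deciding whether one such term exists.
\end{abstract}

\section{Introduction}

The multilinear detection problem asks whether the polynomial computed by a monotone arithmetic circuit has a multilinear term of degree $k$. It captures the search for paths, trees and packings on $k$ elements. Building on work of Koutis~\cite{Koutis}, Williams~\cite{Williams} solved it in randomized $O^*(2^k)$ time, where $O^*$ hides a polynomial in the input length. This is still the best bound known, both for circuits and for directed $k$-path~\cite{KK}, although undirected $k$-path now has a subexponential algorithm~\cite{ALSX}.

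The counting version asks for the sum of the coefficients of these terms. Computing it exactly is $\#{\sf W}[1]$-hard already for paths~\cite{FG}, so one looks for a $(1\pm\varepsilon)$-approximation. Fix $\varepsilon$ for the moment. Brand, Dell and Husfeldt~\cite{BDH} obtained $O^*(4^k)$ time for paths, and Pratt~\cite{Pratt} obtained $O^*(4.075^k)$ for circuits. Lokshtanov, Saurabh and Zehavi~\cite{LSZ} lowered these bounds to $O^*(2.619^k)$ and $O^*(3.841^k)$. The latter is the best bound for general circuits that we have seen in the literature. This year Koana~\cite{Koana} and Panolan, Saurabh, Zehavi and Xue~\cite{PSZX} reached $O^*(2^k)$ for paths, as conjectured by Koutis and Williams~\cite{KW}. For trees, the bound of~\cite{PSZX} is $(2+\eta)^k n^{O_\eta(1)}$ for each $\eta>0$.

In this note we obtain $O^*(2^k\varepsilon^{-2})$ for \emph{every} monotone circuit, which strengthens Williams's theorem from detection to approximate counting. In particular the base is exactly $2$ for trees and for all patterns of bounded treewidth. The same bound holds when we count only the terms that form a basis of a given matroid represented in characteristic two. We also show that any future improvement of the base for detection carries over to counting. We do not lower the base $2$ for detection itself. Moreover, our polynomial factor has large constant degree, whereas the bound of~\cite{Williams} is linear in the circuit size.

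Exterior algebra over the reals is good for counting, but a general product in it is not known to be computable in $O^*(2^k)$ time. In characteristic two, products are fast but counts are lost. We stay in characteristic two. We first replace the circuit by products of a \emph{constant} number of short explicit polynomials. With so few factors, random rescaling of the terms turns the sum we want into a maximum, at the loss of only a polynomial factor, and a maximum can be found in characteristic two.

The ingredients have clear precedents. The splitting of circuits comes from~\cite{VSBR,AV}, and related splittings are used in~\cite{BKKN,KK,PSZX}. Our short polynomials are representative weight functions in the sense of~\cite{LSZ}. We build them by sampling from successive representative families~\cite{FLPS}, in the spirit of code sparsification~\cite{KPS}. Estimating a sum by a random maximum is an old idea~\cite{FM,BS}. Our passage from decision to a rough count and then to a sharp one follows the plan of Dell, Lapinskas and Meeks~\cite{DLM} (see also~\cite{SJ}), whose reduction loses a factor $k^{O(k)}$ if applied directly. The algebraic test is a form of determinantal sieving~\cite{EKW}. Our contribution is to combine these tools so that no loss multiplies $2^k$ by more than a polynomial.

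\section{Preliminaries}

Logarithms are binary unless written $\ln$. A \emph{monotone circuit} has input gates labelled by variables $x_1,\ldots,x_n$, $\times$ gates of fan-in two, and $+$ gates of any fan-in whose incoming wires carry positive integer scalars. Its size $s\ge n$ is the length of its description in bits. For $A\subseteq[n]$, let $x^A=\prod_{i\in A}x_i$, and let $Q[A]$ be the coefficient of $x^A$ in a polynomial $Q$.

Let $M$ be a $k\times n$ matrix over a finite field $F$ of characteristic two, where $k\le n$. For sets $A_1,\ldots,A_q\subseteq[n]$ whose sizes sum to $k$, let $\det(A_1,\ldots,A_q)$ be the determinant formed by listing the columns of $M$ indexed by each set in turn. It is zero if two of the sets meet. For any set $A$, let $\mu_A$ be its vector of minors, so $\mu_A(I)=\det M[I,A]$ for $I\subseteq[k]$ with $|I|=|A|$. The empty minor is $1$. Laplace's expansion has no signs in characteristic two:
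\begin{equation}\label{laplace}
\det(A_1,\ldots,A_q)=\sum_{\substack{I_1\cup\cdots\cup I_q=[k]\\ |I_i|=|A_i|}}\ \prod_{i=1}^q \mu_{A_i}(I_i).
\end{equation}
The quantity to be approximated is the integer
\[Z(P)=\sum_{|A|=k,\ \det(A)\neq0}P[A].\]
If $M$ is a Vandermonde matrix on $n$ distinct field elements, then $Z(P)$ is the sum of all the multilinear coefficients of degree $k$.

\paragraph{Example} Let $k=2$ and $P=(x_1+x_2+x_3)^2$. For a Vandermonde matrix, $Z(P)=6$. For $M=\left[\begin{smallmatrix}1&1&0\\0&0&1\end{smallmatrix}\right]$ the term $2x_1x_2$ is excluded, and $Z(P)=4$.

\paragraph{Splitting a Circuit} A circuit is \emph{homogeneous} if each gate $u$ computes a nonzero homogeneous polynomial $[u]$, whose degree we call $\deg u$. In such a circuit, name the inputs of each $\times$ gate $u$ as $u'$ and $u''$, with $\deg u'\ge\deg u''$. Following~\cite{VSBR}, put $[u:u]=1$, and for $u\neq v$ put
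\[[u:v]=\begin{cases}0&\text{if $u$ is an input gate,}\\ \sum_j c_j[u_j:v]&\text{if $u$ is the $+$ gate $\sum_j c_ju_j$,}\\ [u':v]\cdot[u'']&\text{if $u$ is a $\times$ gate.}\end{cases}\]
By induction, $[u:v]$ is zero or homogeneous of degree $\deg u-\deg v$, and we can tell which in polynomial time. We call the polynomials $[u]$ and $[u:v]$ \emph{atoms}. The next fact is standard, and we include a proof for completeness.

\begin{proposition}[cf.~\cite{VSBR,AV}]\label{split}
Fix $h\ge1$ and let $q=5^h$. Given a homogeneous circuit of size $s$ for a polynomial $P$ of degree $k\ge2^h$, we can find in polynomial time an identity $P=\sum_j\prod_{i=1}^qQ_{j,i}$ with at most $s^q$ summands, in which each $Q_{j,i}$ is a nonzero atom of degree at most $k/2^h$.
\end{proposition}

\begin{proof}
For $m\ge1$, let $\Gamma_m$ be the set of $\times$ gates $w$ with $\deg w>m\ge\deg w'$. We claim that if $\deg u>m\ge\deg v$, then
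\[[u]=\sum_{w\in\Gamma_m}[u:w][w'][w'']\qquad\text{and}\qquad[u:v]=\sum_{w\in\Gamma_m}[u:w][w':v][w''].\]
Use induction on $u$, which is neither $v$ nor an input gate. If $u$ is a $+$ gate, both identities follow by linearity. If $u$ is a $\times$ gate with $\deg u'>m$, multiply the identities for $u'$ by $[u'']$. Otherwise $u\in\Gamma_m$. Then every other $w\in\Gamma_m$ has $[u:w]=0$, since $\deg u'<\deg w$, and the summand $w=u$ equals the left side by definition.

Now take an atom of degree $d\ge2$, and drop zero summands throughout. If the atom is $[u]$, the first identity with $m=\lfloor d/2\rfloor$ gives factors of degree at most $d/2$. If it is $[u:v]$, use the second identity with $m=\deg v+\lfloor d/2\rfloor$. The first two factors then have degree at most $d/2$. The factor $[w'']$ has degree at most $d$, and we expand it by the first identity if its degree exceeds $d/2$. In both cases we get at most $s^2$ products, each of at most five atoms of degree at most $d/2$.

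Apply this for $h$ rounds, starting from the output gate and leaving atoms of degree at most one alone. Pad the products with atoms $[u:u]=1$. There are at most $s^{2(1+5+\cdots+5^{h-1})}\le s^q$ summands.
\end{proof}

\section{Algorithm for Counting Multilinear Terms}

Let $H$ be a rooted tree on $k$ vertices, and let $G$ be a graph on $[n]$. For $b\in V(H)$ and $v\in[n]$, define
\[P_{b,v}=x_v\prod_{c\text{ a child of }b}\ \sum_{w:\,vw\in E(G)}P_{c,w}.\]
Let $P_H=\sum_vP_{r,v}$, where $r$ is the root. This describes a monotone circuit of polynomial size, and induction on $H$ gives the following.

\begin{proposition}
$P_H=\sum_\phi\prod_{b\in V(H)}x_{\phi(b)}$, where $\phi$ ranges over the homomorphisms from $H$ to $G$.
\end{proposition}

Thus the multilinear coefficients of $P_H$ sum to the number of embeddings of $H$ in $G$. The same polynomial has a monotone circuit of size $n^{O(t)}$ when $H$ is any graph of treewidth $t$~\cite{FLRSR}. The bounds announced for subgraphs are therefore special cases of our main result.

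\begin{theorem}\label{main}
There is a randomized algorithm that takes a monotone circuit for a polynomial $P(x_1,\ldots,x_n)$, a $k\times n$ matrix $M$ over a finite field of characteristic two, and $\varepsilon\in(0,1)$, and runs in $O^*(2^k\varepsilon^{-2})$ time. With probability at least $4/5$ its output lies between $(1-\varepsilon)Z(P)$ and $(1+\varepsilon)Z(P)$. If $Z(P)=0$, its output is always $0$.
\end{theorem}

As usual, the median of $O(\log(1/\delta))$ runs fails with probability at most $\delta$.

\begin{remark}\label{rem}
Set $h=6$ and $q=5^h$. We may assume $k\ge2^h$, since otherwise we can list all terms of degree at most $k$ in polynomial time. We may assume $|F|\ge20q$, by passing to an extension field. We may also assume that the circuit is homogeneous and that $P$ has degree $k$. To arrange this, replace each gate by gates for its homogeneous parts of degrees $1,\ldots,k$, and delete those that compute zero. The size grows by a polynomial factor. If the degree-$k$ part of the output is deleted, the answer is $0$.
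\end{remark}

Most of the work goes into an algorithm that estimates $Z(P)$ within a polynomial factor. We sharpen the estimate afterwards. Number the atoms $1,\ldots,a$, so that each comes after those in its definition; here $a\le2s^2$. Set
\[D=\binom{k}{\lfloor k/2^h\rfloor},\qquad\gamma=\frac1{2ka},\qquad T=\lceil12\gamma^{-2}\ln(80an^k)\rceil,\]
\[\Delta=\lceil80aTD(1+k\ln n)\rceil,\qquad L=\lceil\log(s^q\Delta)\rceil.\]

We need one subroutine. Let $R$ be an explicitly listed polynomial with nonnegative integer coefficients, homogeneous of degree between $1$ and $k/2^h$. To \emph{thin} $R$, first discard every term that is not multilinear, and every term $x^A$ with $\mu_A=0$. Go through the remaining sets $A$ in order of decreasing $R[A]$, and place them in initially empty layers $1,2,\ldots$. The set $A$ goes in the first layer $t=t(A)$ such that $\mu_A$ is outside the span of the vectors of the sets already there. Let $m_A$ be the largest power of two that is at most $\max\{1,t(A)/T\}$. Independently for each $A$, keep its term with probability $1/m_A$, and multiply the coefficient by $m_A$ if it is kept.

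\paragraph{Algorithm}
{\em
\begin{enumerate}
\item Write $P=\sum_j\prod_{i=1}^qQ_{j,i}$ as in Proposition~\ref{split}.

\item Go through the nonzero atoms $Q$ of degree at most $k/2^h$ in order, and compute explicit polynomials $\tilde Q$. If $Q$ has degree $0$, let $\tilde Q=Q$. Otherwise take the variable, sum or product that defines $Q$, substitute the polynomials already computed for the atoms in it, expand, and thin the result. If some $\tilde Q$ has more than $\Delta$ terms, stop and output $0$.

\item An \emph{item} is a triple $u=(j,i,A)$ such that $c_u=\tilde Q_{j,i}[A]$ is positive. Independently for each item, pick a uniform $\rho_u\in F$ and an integer $g_u\in\{0,\ldots,L\}$ with $\Pr[g_u\ge t]=2^{-t}$ for $0\le t\le L$. Let $e_u=\lfloor\log c_u\rfloor+g_u$.

\item With a new variable $z$, compute in $F[z]$
\[f_{j,i}(X)=\sum_{\substack{I\subseteq X\\|I|=\deg Q_{j,i}}}\ \sum_{u=(j,i,A)}\rho_u\,\mu_A(I)\,z^{e_u}\quad\text{for all }X\subseteq[k],\qquad\Phi=\sum_j\sum_{X\subseteq[k]}\prod_{i=1}^qf_{j,i}(X).\]
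Output $2^{\deg\Phi}$, or $0$ if $\Phi=0$.
\end{enumerate}
}

\paragraph{Runtime} All integers involved have polynomial length. Indeed, the scalars at a gate sum to at most $2^s$, an atom of degree $0$ is at most $2^{s^2}$, and thinning multiplies a coefficient by at most $n^k$. By induction, if atom number $i$ has degree $p\ge1$, then the coefficients of its polynomial $\tilde Q$ sum to at most $(2^{s^2}n^k)^{pi}$. In particular, the exponents $e_u$ are polynomially bounded.

Each $\tilde Q$ has at most $\Delta=O^*(D)$ terms, so a polynomial to be thinned has $O^*(D^2)$ terms and at most that many layers. Each vector $\mu_A$ has at most $D$ entries. If the layers are kept in echelon form, testing one vector against one layer takes $O^*(D^2)$ time. Hence Step~2 takes $O^*(D^6)$ time. The binary entropy of $1/64$ is less than $1/8$, so $D^6\le2^{3k/4}$.

In Step~4 there are polynomially many pairs $(j,i)$. For each pair, we first tabulate the inner sum for all $I$, in $O^*(\Delta D)$ time. The fast zeta transform then gives all the subset sums $f_{j,i}(X)$ with $k2^k$ additions (cf.~\cite{BHK}). In this way the length of the lists is added to $2^k$ rather than multiplied by it. Forming $\Phi$ takes $O^*(2^k)$ further operations on polynomials of polynomial degree. The total time is $O^*(2^k)$.

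\paragraph{Correctness} We first show that Step~2 nearly preserves $Z$. All polynomials in the $x_i$ below are homogeneous with nonnegative coefficients. If $Q$ has degree $p$ and $B\subseteq[n]$ has size $k-p$, let
\[\langle Q,B\rangle=\sum_{|A|=p,\ \det(A,B)\ne0}Q[A].\]
Thus $Z(P)=\langle P,\varnothing\rangle$. Write $Q\approx_\alpha Q'$ if $e^{-\alpha}\langle Q,B\rangle\le\langle Q',B\rangle\le e^\alpha\langle Q,B\rangle$ for every $B$. This relation is preserved by nonnegative linear combinations, and errors add along a chain of such relations. Errors also add under products of degree at most $k$: if $Q\approx_\alpha Q'$ and $R\approx_\beta R'$, then $QR\approx_{\alpha+\beta}Q'R'$. To see this, replace one factor at a time, using
\[\langle QR,B\rangle=\sum_{|C|=\deg R,\ C\cap B=\varnothing}R[C]\,\langle Q,B\cup C\rangle.\]

\begin{proposition}\label{thin}
With probability at least $1-1/(20a)$, thinning $R$ gives a polynomial $R'\approx_\gamma R$ with at most $\Delta$ terms.
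\end{proposition}

\begin{proof}
Fix $B$ and let $W=\langle R,B\rangle$. By~\eqref{laplace}, $\det(A,B)$ is a linear function of $\mu_A$. So the terms discarded at the start contribute nothing, and $\langle R',B\rangle$ has mean $W$. If $W=0$ then $\langle R',B\rangle=0$, so assume $W>0$.

Consider a set $A$ in some layer with $\det(A,B)\neq0$. When $A$ was placed, $\mu_A$ lay in the span of each layer before $t(A)$. By linearity, each of those layers then contained a set $A'$ with $\det(A',B)\ne0$, and $R[A']\ge R[A]$ because $A'$ was placed earlier. Therefore
\[W\ge t(A)\,R[A].\]
If $m_A=1$, the contribution of $A$ to $\langle R',B\rangle$ is not random. If $m_A>1$, it lies between $0$ and $m_AR[A]\le t(A)R[A]/T\le W/T$. The contributions are independent, and their variances sum to at most $W^2/T$. Bernstein's inequality gives
\[\Pr\big[\,|\langle R',B\rangle-W|>\gamma W/2\,\big]\le2e^{-\gamma^2T/12}\le\frac1{40an^k}.\]
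There are at most $n^k$ sets $B$, and $[1-\gamma/2,1+\gamma/2]\subseteq[e^{-\gamma},e^\gamma]$. So $R'\approx_\gamma R$ except with probability $1/(40a)$.

There are at most $n^k$ nonempty layers. Layer $t$ holds at most $D$ sets, since their vectors are linearly independent, and each is kept with probability at most $2T/t$. The expected number of terms of $R'$ is thus at most $2TD(1+k\ln n)\le\Delta/(40a)$. Markov's inequality finishes the proof.
\end{proof}

Hence, with probability at least $19/20$, every thinning in Step~2 succeeds. Suppose this happens. We claim that if atom number $i$ is $Q$ and has degree $p$, then $\tilde Q\approx_{pi\gamma}Q$. This is clear for $p=0$. For $p\ge1$, induction and the rules for sums and products bound the error before thinning by $p(i-1)\gamma$, and thinning adds $\gamma$. This proves the claim. Now $pi\gamma\le p/(2k)$, and the degrees in each product of Step~1 sum to $k$. So $\tilde P=\sum_j\prod_i\tilde Q_{j,i}$ satisfies $\tilde P\approx_{1/2}P$, and
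\begin{equation}\label{close}
Z(P)/2\le Z(\tilde P)\le2Z(P).
\end{equation}

Next we pass from a sum to a maximum. Let $U_i$ be the set of items with second coordinate $i$, so that $|U_i|\le2^L$. Call $(u_1,\ldots,u_q)\in U_1\times\cdots\times U_q$ a \emph{solution} if its items have the same first coordinate and their sets satisfy $\det(A_1,\ldots,A_q)\ne0$. Give a solution the weight $\prod_ic_{u_i}$, and give all other tuples weight $0$. The total weight is exactly $Z(\tilde P)$. Let $\lambda=4(q+3)$.

\begin{proposition}\label{max}
Let $w$ be any nonnegative function on $U_1\times\cdots\times U_q$, with sum $W$, and let
\[Y=\max\ w(u_1,\ldots,u_q)\,2^{g_{u_1}+\cdots+g_{u_q}}.\]
With probability at least $9/10$, we have $W/(2\lambda)^q\le Y\le20(1+L/2)^qW$.
\end{proposition}

\begin{proof}
Assume $W>0$. Since $\E[2^{g_u}]=1+L/2$, bounding the maximum by the sum gives $\E[Y]\le(1+L/2)^qW$. So the upper bound fails with probability at most $1/20$.

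For the lower bound, first consider one coordinate. Let $y_u\ge0$, for $u\in U_i$, be fixed numbers with sum $S>0$, and let $\theta=S/\lambda$. We claim that
\begin{equation}\label{one}
\Pr\big[\max_uy_u2^{g_u}<\theta\big]\le e^{-\lambda/4}.
\end{equation}
This is trivial if some $y_u\ge\theta$, so suppose not. The numbers $y_u<\theta2^{-L}$ sum to at most $\theta\le S/2$. For every other $u$ we have $1\le\lceil\log(\theta/y_u)\rceil\le L$, so $y_u2^{g_u}\ge\theta$ with probability at least $y_u/(2\theta)$. These events are independent, and their probabilities sum to at least $S/(4\theta)=\lambda/4$. This proves~\eqref{one}.

We now show by induction on $d$ that for a function of $d$ coordinates, with sum $W$ and rescaled maximum $Y$,
\[\Pr[Y<W/(2\lambda)^d]\le\beta_d:=(2^d-1)e^{-\lambda/4}.\]
For $d=0$ we have $Y=W$. For $d\ge1$, let $W_u$ and $Y_u$ be the sum and the rescaled maximum over the other $d-1$ coordinates when the first is fixed to $u$. Then $Y=\max_uY_u2^{g_u}$. Call $u$ bad if $Y_u<W_u/(2\lambda)^{d-1}$. The expected sum of $W_u$ over bad $u$ is at most $\beta_{d-1}W$. So except with probability $2\beta_{d-1}$ that sum is at most $W/2$, in which case $\sum_uY_u\ge W/(2(2\lambda)^{d-1})$. The $Y_u$ are independent of the random integers of the first coordinate, so we may condition on them and apply~\eqref{one} with $y_u=Y_u$. The total failure probability is at most $2\beta_{d-1}+e^{-\lambda/4}=\beta_d$.

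Finally, $\beta_q<e^{-3}<1/20$.
\end{proof}

It remains to check that Step~4 finds this maximum, up to rounding.

\begin{proposition}\label{sieve}
$\Phi=\sum\det(A_1,\ldots,A_q)\prod_{i=1}^q\rho_{u_i}z^{e_{u_i}}$, where the sum is over all solutions $(u_1,\ldots,u_q)$ and $A_i$ is the set of the item $u_i$.
\end{proposition}

\begin{proof}
Expand the products in the definition of $\Phi$. A choice of $j$, of items $u_i$ and of sets $I_i$ occurs once for each $X$ containing $I_1\cup\cdots\cup I_q$. The number of such $X$ is even unless this union is $[k]$, and then it is one. Since $F$ has characteristic two, only the latter choices survive. Now apply~\eqref{laplace}.
\end{proof}

Every monomial of $\tilde Q$ is a monomial of $Q$, whatever the random choices. So if $Z(P)=0$, there are no solutions and the output is $0$.

Suppose that $Z(P)>0$ and that every thinning succeeds. Let $e^*$ be the largest value of $\sum_ie_{u_i}$ over all solutions, and let $Y$ be as in Proposition~\ref{max} for the weights defined above. Rounding loses a factor of at most two per item, so $2^{-q}Y\le2^{e^*}\le Y$. Distinct solutions give distinct monomials in the $\rho_u$. By Proposition~\ref{sieve}, the coefficient of $z^{e^*}$ in $\Phi$ is therefore a nonzero polynomial of degree $q$ in the $\rho_u$, and all higher coefficients vanish. By the Schwartz--Zippel Lemma, $\deg\Phi=e^*$ except with probability $q/|F|\le1/20$.

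The failure probabilities sum to at most $1/20+1/10+1/20=1/5$. Using~\eqref{close}, we conclude that with probability at least $4/5$ the output lies between $Z(P)/K$ and $K\cdot Z(P)$, where
\[K=40(1+L)^q(4\lambda)^q.\]
Because $q$ is a constant, $K$ is polynomially bounded.

\paragraph{Sharpening the Estimate} We finish with importance sampling, much as in~\cite{DLM}. Let $w$ be a nonnegative integer function on $\{0,1\}^d$, with sum $W$. For a string $\sigma$ of length at most $d$, let $W_\sigma$ be the sum of $w$ over the strings beginning with $\sigma$.

\begin{proposition}\label{sharp}
Suppose a routine, given $\sigma$, returns an integer between $W_\sigma/K$ and $KW_\sigma$ with probability at least $4/5$. Then $O(d^3K^2\varepsilon^{-2})$ calls to the routine and evaluations of $w$ suffice to approximate $W$ within a factor $1\pm\varepsilon$, with probability at least $17/20$. If $W=0$, the output is always $0$.
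\end{proposition}

\begin{proof}
Let $\hat W_\sigma$ be the median of $O(d)$ calls. With probability at least $19/20$, these estimates are within a factor $K$ for all of the fewer than $2^{d+1}$ strings $\sigma$ at once. We compute only those we need, but for the analysis we regard them all as fixed in advance and within that factor.

Let $N=\lceil40dK^2\varepsilon^{-2}\rceil$. We keep a list of strings with multiplicities $m_\sigma$, starting with the empty string at multiplicity one. In each of $d$ rounds, replace every string by its two one-bit extensions, which inherit its multiplicity. Discard those with $\hat W_\sigma=0$, and let $\hat S=\sum m_\sigma\hat W_\sigma$ over the rest. Let $\pi_\sigma$ be $\min\{1,Nm_\sigma\hat W_\sigma/\hat S\}$ rounded up to a power of two. Keep each $\sigma$ independently with probability $\pi_\sigma$, and divide its multiplicity by $\pi_\sigma$. After the last round, output $\sum m_\sigma w(\sigma)$.

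Let $S_t=\sum m_\sigma W_\sigma$ after round $t$. Then $S_0=W$, and $S_d$ is the output. Given the first $t$ rounds, $S_{t+1}$ has mean $S_t$ and variance at most
\[\sum_{\pi_\sigma<1}\frac{(m_\sigma W_\sigma)^2}{\pi_\sigma}\le\frac{\hat S}{N}\sum_\sigma m_\sigma W_\sigma\frac{W_\sigma}{\hat W_\sigma}\le\frac{K^2S_t^2}{N}.\]
So $S_d$ has mean $W$ and variance at most $((1+K^2/N)^d-1)W^2\le\varepsilon^2W^2/20$. By Chebyshev's inequality, it is inaccurate with probability at most $1/20$.

In expectation at most $2N$ strings survive a round. We stop and output $0$ if the total number of survivors exceeds $40dN$, which happens with probability at most $1/20$. This bounds the number of calls and evaluations by $O(d^2N)$.
\end{proof}

To prove Theorem~\ref{main}, take $d=n$ and identify strings of length $n$ with subsets of $[n]$. Let $w(A)=P[A]$ if $|A|=k$ and $\det(A)\ne0$, and let $w(A)=0$ otherwise. Then $W=Z(P)$. Since $P$ is homogeneous of degree $k$, inclusion--exclusion gives
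\[P[A]=\sum_{X\subseteq A}(-1)^{k-|X|}P(\mathbf 1_X)\qquad\text{for }|A|=k,\]
where $\mathbf 1_X$ is the indicator vector of $X$. So $w$ can be evaluated in $O^*(2^k)$ time.

Given a prefix $\sigma$, let $J=\{i:\sigma_i=1\}$. Let $P_\sigma$ consist of the terms of $P$ that avoid every $x_i$ with $\sigma_i=0$ and have total degree $|J|$ in the variables indexed by $J$. A multilinear term has degree $|J|$ in those variables exactly when it contains them all, so $W_\sigma=Z(P_\sigma)$. To get a monotone circuit of polynomial size for $P_\sigma$, set the forbidden variables to zero, split each gate according to the degree in the variables of $J$, and delete the gates that compute zero.

Our algorithm, run on this circuit, is the routine required by Proposition~\ref{sharp}, with one polynomial bound $K$ for all $\sigma$. A new multiplicity is at most $\hat S$, so the numbers grow by only polynomially many bits per round. The total time is $O^*(2^k\varepsilon^{-2})$, and Theorem~\ref{main} is proved.

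\paragraph{Using a Faster Detector} The same argument shows that detection and approximate counting have the same optimal base.

\begin{theorem}\label{transfer}
Suppose that multilinear terms of degree $k$ in monotone circuits can be detected in randomized $O^*(c^k)$ time, for some $c\ge1$. Then for every fixed $\eta>0$, the sum of their coefficients can be approximated within a factor $1\pm\varepsilon$, with probability at least $4/5$, in $(c+\eta)^k\poly(s/\varepsilon)$ time.
\end{theorem}

\begin{proof}
Let $M$ be a Vandermonde matrix, and let $h$ be a constant to be chosen. Run Steps~1 and~2 once, with $\varepsilon\gamma/4$ in place of $\gamma$. Now $\Delta=D\cdot\poly(s/\varepsilon)$, and $\tilde P\approx_{\varepsilon/8}P$ with probability at least $19/20$.

Encode tuples of items by strings of $qL$ bits, and let $w$ be the weight of the tuple, or $0$ for an invalid string. We apply Proposition~\ref{sharp} to this $w$, with error $\varepsilon/4$. Evaluating $w$ is immediate. Fixing a prefix amounts to deleting items, so by Proposition~\ref{max} the required routine only has to pick the $g_u$ and find $e^*$ for the remaining items.

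To do so, try every $j$ and each of the polynomially many vectors $(t_1,\ldots,t_q)$ of possible exponents. Ask the detector, with its error suitably reduced, whether
\[\prod_{i=1}^q\ \sum_{u=(j,i,A):\ e_u=t_i}x^A\]
has a multilinear term. Then $e^*$ is the largest $\sum_it_i$ that gets a positive answer, and the routine returns $0$ if there is none.

Each of these circuits has size $D\cdot\poly(s/\varepsilon)$. The total time is thus $c^kD^b\poly(s/\varepsilon)$ for a constant $b$ that does not depend on $h$. Choose $h$ so large that $c^kD^b\le(c+\eta)^k$.
\end{proof}

\section{Conclusion}

Two questions remain open.
\begin{itemize}
\item Can Theorem~\ref{main} be achieved in polynomial space, or with a linear dependence on the circuit size? Both are possible for detection~\cite{Williams}. We rely on explicit lists of exponential length, and we enumerate tuples of gates when splitting the circuit.

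\item Can multilinear terms be detected in $O^*(c^k)$ time for some $c<2$? By Theorem~\ref{transfer}, the answer is the same for approximate counting. A positive answer would also beat the best known bounds for directed $k$-path and for Set Cover with sets of unbounded size (see~\cite{KK}).
\end{itemize}

\begin{thebibliography}{99}\small

\bibitem{AV} M.~Agrawal and V.~Vinay. Arithmetic circuits: a chasm at depth four. \emph{FOCS}, 2008.

\bibitem{ALSX} Ajaykrishnan E~S, D.~Lokshtanov, S.~Saurabh, and J.~Xue. After ETH: subexponential parameterized algorithms for undirected paths and cycles. arXiv:2612.13406, 2026.

\bibitem{BS} A.~Barvinok and A.~Samorodnitsky. Random weighting, asymptotic counting, and inverse isoperimetry. \emph{Israel J. Math.}, 2007.

\bibitem{BHK} A.~Bj\"orklund, T.~Husfeldt, and M.~Koivisto. Set partitioning via inclusion-exclusion. \emph{SIAM J. Comput.}, 2009.

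\bibitem{BKKN} A.~Bj\"orklund, P.~Kaski, T.~Koana, and J.~Nederlof. Kronecker scaling of tensors with applications to arithmetic circuits and algorithms. Preprint, 2025.

\bibitem{BDH} C.~Brand, H.~Dell, and T.~Husfeldt. Extensor-coding. \emph{STOC}, 2018.

\bibitem{DLM} H.~Dell, J.~Lapinskas, and K.~Meeks. Approximately counting and sampling small witnesses using a colorful decision oracle. \emph{SIAM J. Comput.}, 2022.

\bibitem{EKW} E.~Eiben, T.~Koana, and M.~Wahlstr\"om. Determinantal sieving. \emph{SODA}, 2024.

\bibitem{FM} P.~Flajolet and G.~N.~Martin. Probabilistic counting algorithms for data base applications. \emph{J. Comput. Syst. Sci.}, 1985.

\bibitem{FG} J.~Flum and M.~Grohe. The parameterized complexity of counting problems. \emph{SIAM J. Comput.}, 2004.

\bibitem{FLPS} F.~V.~Fomin, D.~Lokshtanov, F.~Panolan, and S.~Saurabh. Efficient computation of representative families with applications in parameterized and exact algorithms. \emph{J. ACM}, 2016.

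\bibitem{FLRSR} F.~V.~Fomin, D.~Lokshtanov, V.~Raman, S.~Saurabh, and B.~V.~R.~Rao. Faster algorithms for finding and counting subgraphs. \emph{J. Comput. Syst. Sci.}, 2012.

\bibitem{KPS} S.~Khanna, A.~Putterman, and M.~Sudan. Code sparsification and its applications. \emph{SODA}, 2024.

\bibitem{Koana} T.~Koana. Approximate counting of $k$-paths in $O^*(2^k)$ time. arXiv:2609.26246, 2026.

\bibitem{KK} T.~Koana and S.~Kumabe. On problems exactly as hard as ${\sf FPT}={\sf W}[1]$. arXiv:2612.10657, 2026.

\bibitem{Koutis} I.~Koutis. Faster algebraic algorithms for path and packing problems. \emph{ICALP}, 2008.

\bibitem{KW} I.~Koutis and R.~Williams. Algebraic fingerprints for faster algorithms. \emph{Commun. ACM}, 2016.

\bibitem{LSZ} D.~Lokshtanov, S.~Saurabh, and M.~Zehavi. Efficient computation of representative weight functions with applications to parameterized counting. \emph{SODA}, 2021.

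\bibitem{PSZX} F.~Panolan, S.~Saurabh, M.~Zehavi, and J.~Xue. Counting paths and trees via exterior algebra. arXiv:2609.14682, 2026.

\bibitem{Pratt} K.~Pratt. Waring rank, parameterized and exact algorithms. \emph{FOCS}, 2019.

\bibitem{SJ} A.~Sinclair and M.~Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. \emph{Inf. Comput.}, 1989.

\bibitem{VSBR} L.~G.~Valiant, S.~Skyum, S.~Berkowitz, and C.~Rackoff. Fast parallel computation of polynomials using few processors. \emph{SIAM J. Comput.}, 1983.

\bibitem{Williams} R.~Williams. Finding paths of length $k$ in $O^*(2^k)$ time. \emph{Inf. Process. Lett.}, 2009.

\end{thebibliography}

\end{document}
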